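\documentclass[12pt]{article}

\usepackage{amssymb,amsthm,amsmath,fullpage}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Con}{\mathcal{C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Simplicity of the least Rayleigh quotient for the Sobolev inequality on convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the minimizers of $\|Du\|_2^2/\|u\|_q^2$ over $H^1_0(\Omega)$, where $\Omega\subset\R^n$ is an arbitrary bounded convex domain and $q>2$. We show that $u^{-(q-2)/3}$ is convex for every positive minimizer $u$ when $q\le 2+4/(5n)$. For an absolute constant $c>0$ and $q\le 2+c/n$, we then prove that minimizers are unique up to a scalar factor and that the minimum satisfies a Brunn--Minkowski inequality. These exponents do not depend on the domain, and they make up a fixed fraction of the subcritical range in every dimension $n\ge3$. As an application, the inverse iteration scheme and the doubly nonlinear flow of Hynd and Lindgren converge for this quotient on every convex domain.
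\end{abstract}

\section{Introduction}
The first Dirichlet eigenvalue $\lambda_2(\Omega)$ of a bounded convex domain $\Omega\subset\R^n$ has three classical properties. Its eigenfunctions are the multiples of a single positive function. This function is log-concave. And $\lambda_2^{-1/2}$ is concave under Minkowski addition of domains. The last two go back to Brascamp and Lieb \cite{BL}.

This paper concerns the same three properties for the optimal constant in the Sobolev inequality,
\begin{equation}\label{lam}
\lambda_q(\Omega):=\inf\left\{\frac{\int_\Omega|Du|^2dx}{\left(\int_\Omega|u|^qdx\right)^{2/q}}: u\in H^1_0(\Omega)\setminus\{0\}\right\}.
\end{equation}
Throughout, $n\ge 2$, the set $\Omega$ is bounded, open and convex, and $q>2$ is subcritical, that is, $q(n-2)<2n$. The infimum is attained, and we call the minimizers \emph{extremals}. Each extremal has a multiple that solves the Lane--Emden problem
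\begin{equation}\label{LE}
-\Delta u=u^{q-1},\qquad u>0\ \text{ in }\Omega,\qquad u\in H^1_0(\Omega).
\end{equation}

Hynd and Lindgren \cite{HL} introduced two schemes for approximating least Rayleigh quotients such as \eqref{lam}. Their convergence theorems rest on the following hypothesis.

\begin{defn}
The number $\lambda_q(\Omega)$ is \emph{simple} if any two extremals are proportional.
\end{defn}

For $q\le2$, simplicity follows from a convexity property of the functional. For $q>2$ it fails on dumbbell domains \cite{Dancer}, and it is a long-standing problem whether it holds on convex ones; see \cite{BF}. In the plane, Lin \cite{Lin} proved that extremals are unique and that $u^{-(q-2)/2}$ is convex, and \cite{BF} removed the smoothness assumptions. Very recently, uniqueness of all solutions of \eqref{LE} in planar convex domains was obtained in \cite{CLPZZ,BCDT}.

Much less is known for $n\ge3$. Uniqueness holds in balls \cite{GNN}, and for nearly critical exponents in certain symmetric domains \cite{Grossi}. It also holds for $q<q_0(\Omega)$, where $q_0(\Omega)>2$ comes from a compactness argument \cite{Lin,DGP,BrL}. Lee and V\'azquez \cite{LV} constructed a solution of \eqref{LE} with $u^{-(q-2)/2}$ convex, but their construction does not show that it is an extremal. We are not aware of any pair $n\ge3$, $q>2$ for which extremals were known to be unique, or to have convex level sets, on all convex domains. Our first theorem concerns their shape.

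\begin{thm}\label{ConcThm}
Suppose $2<q\le 2+\frac{4}{5n}$ and $u$ is a positive extremal. Then $u^{-(q-2)/3}$ is convex, and $u^{-(q-2)/2}$ has a positive definite Hessian. In particular, $u$ has exactly one critical point and its superlevel sets are strictly convex.
\end{thm}

This is the main step toward the other two properties.

\begin{thm}\label{MainThm}
There is an absolute constant $c>0$ such that the following hold whenever $n\ge2$ and $2<q\le 2+c/n$.\\
(i) $\lambda_q(\Omega)$ is simple for every bounded convex domain $\Omega\subset\R^n$.\\
(ii) With $\alpha:=2-n+2n/q$, any two bounded convex domains satisfy
$$
\lambda_q(\Omega_0+\Omega_1)^{-1/\alpha}\ge \lambda_q(\Omega_0)^{-1/\alpha}+\lambda_q(\Omega_1)^{-1/\alpha}.
$$
Equality holds if and only if $\Omega_0$ and $\Omega_1$ are homothetic.
\end{thm}

For $q\le 2$, inequalities of the type (ii) can be found in \cite{BL,Col}.

\begin{rem}
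For $n\ge3$ the subcritical range is $2<q<2+4/(n-2)$. Theorem \ref{ConcThm} covers about one fifth of it when $n$ is large, and Theorem \ref{MainThm} covers a smaller fixed fraction. We do not reach the whole range, and we do not treat solutions of \eqref{LE} with large energy. No smoothness, symmetry or bound on the eccentricity of $\Omega$ is assumed.
\end{rem}

A bound that is uniform in $\Omega$ cannot come from a spectral gap. On a long thin domain, an extremal can be translated at an arbitrarily small cost. We therefore use only arguments that are unaffected by translations. Theorem \ref{ConcThm} follows from two estimates for the set on which $u^{-(q-2)/3}$ has a supporting hyperplane. This set carries more than $7/8$ of the mass $\int u^q$, while its complement is either empty or carries more than $1/8$. For Theorem \ref{MainThm}, we prove a pointwise lower bound for the Hessian of $u^{-(q-2)/2}$ and then compare two extremals at points where the gradients of these powers agree.

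Several ingredients have known sources. The first mass estimate combines the Alexandrov--Bakelman--Pucci method \cite{Cabre} with ideas from transport proofs of Sobolev inequalities \cite{CNV}. Its reference function is a log-concave solution of the logarithmic Schr\"odinger equation, constructed by Gallo, Mosconi and Squassina \cite{GMS}. The second estimate uses a two-point function of the kind introduced for liquid drops by De Philippis and Goldman \cite{DG}; it is an infinitesimal form of the convex envelope method of \cite{ALL}. Minkowski combinations were used in \cite{HLMorrey} to prove simplicity for Morrey's inequality on convex domains.

Section \ref{prelim} collects preliminary facts, and Section \ref{ContactSec} contains the proof of Theorem \ref{ConcThm}. The Hessian bound is established in Section \ref{HessSec}. In Section \ref{CompSec} we prove Theorem \ref{MainThm} and return to the approximation schemes.

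\section{Preliminaries}\label{prelim}
We write
$$
m:=\frac{q}{q-2},\qquad \beta:=m-1=\frac{2}{q-2},\qquad E(\Omega):=\lambda_q(\Omega)^m .
$$
Subcriticality means $m>n/2$, and $E(\tau\Omega)=\tau^{n-2m}E(\Omega)$ for $\tau>0$. A solution of \eqref{LE} is an extremal exactly when $\int_\Omega u^qdx=E(\Omega)$. Solutions of \eqref{LE}, and of equation \eqref{logeq} below, belong to $C^\infty(\Omega)\cap C(\overline\Omega)$ and vanish on $\partial\Omega$. They also belong to $H^2(\Omega)$, since $\Omega$ is convex \cite{Gris}.

Suppose $f\in C^\infty(\Omega)$ tends to $+\infty$ at $\partial \Omega$. Its \emph{contact set} is
$$
\Con(f):=\{x\in\Omega: f(y)\ge f(x)+Df(x)\cdot(y-x)\ \text{for all }y\in\Omega\}.
$$
The Hessian $D^2f$ is positive definite somewhere, namely at a minimum of $f-|x|^2$. If $f$ is convex, then $|Df|\to\infty$ at $\partial\Omega$. If $D^2f>0$ everywhere, then $Df:\Omega\to\R^n$ is a diffeomorphism.

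The following lemma replaces integration by parts up to the boundary.

\begin{lem}\label{BdryLem}
Let $\phi\in C^\infty(\Omega)\cap C(\overline\Omega)\cap H^2(\Omega)$ be positive in $\Omega$ and zero on $\partial\Omega$. Let $Y,Z$ be bounded smooth vector fields on $\Omega$, and let $\sigma$ be a smooth function with $Y\cdot D\phi\ge\sigma\phi$ near $\partial\Omega$. Set
$$
F:=(D\phi\otimes D\phi-\phi D^2\phi)Y-\sigma\phi D\phi+\phi Z .
$$
If $\dv F\ge f-g$ with $f\ge0$ and $g\in L^1(\Omega)$, then $\int_\Omega f\,dx\le\int_\Omega g\,dx$.
\end{lem}
\begin{proof}
Take a smooth nondecreasing function $\chi$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For small $\delta>0$,
\begin{align*}
\int_\Omega\chi(\phi/\delta)\dv F\,dx
&=-\frac1\delta\int_\Omega\chi'(\phi/\delta)\Big\{|D\phi|^2(Y\cdot D\phi-\sigma\phi)-\phi\,(D^2\phi\, Y-Z)\cdot D\phi\Big\}dx\\
&\le C\int_{\{\phi\le2\delta\}}(|D^2\phi|+1)|D\phi|\,dx .
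\end{align*}
The right side tends to zero with $\delta$, and Fatou's lemma gives the claim.
\end{proof}

Next we construct the reference function. We use the following theorem of \cite{GMS}: on every bounded convex domain, the equation $-\Delta U=U\log U^2$ has a positive log-concave solution in $H^1_0$.

\begin{prop}\label{LogProp}
There are $\kappa>0$, $c_0\in\R$ and a positive $\phi\in H^1_0(\Omega)$ with $\|\phi\|_2=1$ such that
\begin{equation}\label{logeq}
-\Delta\phi=W\phi,\qquad W:=c_0+\kappa\log\phi^2,
\end{equation}
and
$$
D^2(-\log\phi)\ge\kappa I,\qquad \int_\Omega|D\phi|^2dx=m\kappa .
$$
\end{prop}
\begin{proof}
1. Fix any $\kappa>0$. After a dilation and a normalization, the theorem just quoted gives a log-concave solution of \eqref{logeq} with $\|\phi\|_2=1$. The convex function $r:=-\log\phi$ solves $\Delta r-|Dr|^2=W=c_0-2\kappa r$. With $L:=\Delta-2Dr\cdot D$, we have $Lr\le W$ and
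\begin{equation}\label{Lree}
Lr_{ee}=2|Dr_e|^2-2\kappa r_{ee}
\end{equation}
for each unit vector $e$. So the least eigenvalue $\mu\ge 0$ of $D^2r$ satisfies $L\mu\le2\mu(\mu-\kappa)$ in the viscosity sense. As $\mu\not\equiv0$, the strong maximum principle gives $\mu>0$.

For $\eta>0$, let $(x_\eta,e)$ minimize $r_{ee}+\eta r$. Then $e$ is an eigenvector for $\mu(x_\eta)$, and \eqref{Lree} gives $0\le2\mu(\mu-\kappa)+\eta W$ at $x_\eta$. If $W(x_\eta)<0$, then $\mu(x_\eta)>\kappa$. Otherwise $x_\eta$ lies in the compact set $\{W\ge0\}$, where $\mu$ has a positive lower bound, and then $\mu(x_\eta)\ge\kappa-C\eta$. Sending $\eta\to0$ shows that $D^2r\ge\kappa I$.

2. Put $H(f):=\int f^2\log f^2dx$. Since $D^2(-\log\phi^2)\ge2\kappa I$, the measure $\phi^2dx$ satisfies the Bakry--\'Emery logarithmic Sobolev inequality (see \cite{BoL}). That is, $\int|Dh|^2\phi^2dx\ge\kappa\int h^2\log h^2\,\phi^2dx$ when $\int h^2\phi^2dx=1$. For $f\in C_c^\infty(\Omega)$ with $\|f\|_2=1$, we take $h=f/\phi$ and obtain
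\begin{equation}\label{LSI}
\int_\Omega|Df|^2dx=\int_\Omega|Dh|^2\phi^2dx+\int_\Omega Wf^2dx\ge c_0+\kappa H(f).
\end{equation}
The outer inequality extends to $H^1_0(\Omega)$, and it is an equality for $f=\phi$.

3. It remains to choose $\kappa$. On the unit sphere of $L^2$ we have $H(f)\le\frac n2\log(C\|Df\|_2^2)$. Since $m>n/2$, the functional $m\log\|Df\|_2^2-H(f)$ has a minimizer $f_*\in H^1_0(\Omega)$ on this sphere. Choose $\kappa:=\|Df_*\|_2^2/m$ and put $\tau:=\|D\phi\|^2_2/\|Df_*\|_2^2$. By \eqref{LSI} and the minimality of $f_*$,
$$
m(\tau-1)\le H(\phi)-H(f_*)\le m\log\tau .
$$
Hence $\tau=1$.
\end{proof}

\section{Contact sets}\label{ContactSec}
We first show that the contact set of any solution is large.

\begin{prop}\label{ABPProp}
Suppose $\beta>n$ and $u$ solves \eqref{LE}. Then
$$
\int_{\Con(-\log u)}u^q\,dx\ge\exp\left(-\frac{n^2}{2\beta(\beta-n)}\right)E(\Omega).
$$
\end{prop}
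\begin{proof}
1. Let $\phi,\kappa,W$ be as in Proposition \ref{LogProp}. Write
$$
\rho:=\phi^2,\quad r:=-\log\phi,\quad M:=D^2r,\qquad s:=-\log u,\quad V:=u^{q-2}.
$$
Then $\Delta s-|Ds|^2=V$ and $V^m=u^q$.

The Legendre transform $s^*$ is convex and Lipschitz on $\R^n$, with gradient in $\overline\Omega$. Suppose it is twice differentiable at $\xi$, which is true for almost every $\xi$. Then $x=Ds^*(\xi)$ lies in $\Con(s)$ and $Ds(x)=\xi$. Expanding the latter relation at nearby slopes gives $D^2s(x)D^2s^*(\xi)=I$. We may therefore define, almost everywhere in $\Omega$,
$$
T:=Ds^*\circ Dr,\qquad A:=D^2s(T)>0,\qquad G:=M^{1/2}A^{-1}M^{1/2},\qquad J:=\det G .
$$
The area formula for $Ds$, followed by the change of variables $\xi=Dr$, yields
\begin{equation}\label{area}
\int_{\Con(s)}u^q\,dx\ge\int_{\R^n}V(Ds^*)^m\det D^2s^*\,d\xi=\int_\Omega V(T)^mJ\,dx .
\end{equation}

2. We claim that
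\begin{equation}\label{linear}
\int_\Omega\tr\big((M-\kappa I)G\big)\rho\,dx\le\int_\Omega\tr(M-\kappa I)\rho\,dx<\infty .
\end{equation}
The right side is finite because $\rho\Delta r=|D\phi|^2+W\rho$. The matrix field
$$
\rho(M-\kappa I)=D\phi\otimes D\phi-\phi D^2\phi-\kappa\phi^2I
$$
has divergence $\rho D(\Delta r-|Dr|^2+2\kappa r)=0$. Assume $0\in\Omega$, let $g$ be a mollification of $s^*$, and set $Y(x):=\tau Dg(Dr(x))-x$ with $\tau\in(0,1)$. The points $x+Y(x)$ lie in the compact set $\tau\overline\Omega\subset\Omega$. Hence $Y\cdot Dr\le r(x+Y)-r(x)\le0$ near $\partial\Omega$, that is, $Y\cdot D\phi\ge0$. Moreover,
$$
\dv\big(\rho(M-\kappa I)Y\big)=\tau\rho\tr\big(M(M-\kappa I)D^2g(Dr)\big)-\rho\tr(M-\kappa I),
$$
and the first term is nonnegative. We apply Lemma \ref{BdryLem} with $\sigma=0$. Then we remove the mollification and send $\tau\to1$, using Fatou's lemma. This gives \eqref{linear}.

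3. Since $Ds(T)=Dr$, the two equations give $V(T)-W=\tr A-\tr M=\tr(M(G^{-1}-I))$. Now use $M-\kappa I\ge0$, $G^{-1}-I\ge I-G$ and $\tr G^{-1}\ge nJ^{-1/n}$ to get
$$
V(T)-n\kappa J^{-1/n}\ge W-n\kappa-\tr\big((M-\kappa I)(G-I)\big).
$$
On the other hand, the weighted arithmetic-geometric mean inequality gives
$$
V(T)-n\kappa J^{-1/n}\le(m-n)\kappa\left(\frac{V(T)^mJ}{(m\kappa)^m}\right)^{1/(m-n)} .
$$
We integrate against $\rho$, using \eqref{linear} and $\int W\rho\,dx=m\kappa$, and find
$$
1\le\int_\Omega\left(\frac{V(T)^mJ}{(m\kappa)^m}\right)^{1/(m-n)}\rho\,dx .
$$
Define $Z(k):=\big(\int_\Omega\rho^{1+1/k}dx\big)^{-k}$ for $k>0$. H\"older's inequality and \eqref{area} imply the first of the bounds
\begin{equation}\label{twobounds}
\int_{\Con(s)}u^qdx\ge(m\kappa)^mZ(\beta-n),\qquad E(\Omega)\le(m\kappa)^mZ(\beta).
\end{equation}
The second follows by using $\phi$ as a test function in \eqref{lam}.

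4. We compare the two bounds as in \cite{FMW}. By Pr\'ekopa's theorem, the function
$$
\Theta(a):=\log\left(a^n\int_\Omega\rho^a\,dx\right)=\log\int_{a\Omega} e^{-2a\,r(y/a)}dy
$$
is concave on $(0,\infty)$, and $\Theta(1)=0$. Hence $k\,\Theta(1+1/k)=nk\log(1+1/k)-\log Z(k)$ is nondecreasing in $k$. The derivative of $k\log(1+1/k)$ is at most $1/(2k^2)$, so
$$
\log Z(\beta)-\log Z(\beta-n)\le n\int_{\beta-n}^\beta\frac{dk}{2k^2}=\frac{n^2}{2\beta(\beta-n)} .
$$
Together with \eqref{twobounds}, this completes the proof.
\end{proof}

The second estimate says that a solution cannot be slightly nonconvex. It holds for every subcritical exponent.

\begin{prop}\label{GapProp}
Suppose $u$ solves \eqref{LE} and $w:=u^{-(q-2)/3}$ is not convex. Then
$$
\int_{\Omega\setminus\Con(w)}u^q\,dx\ge(q-1)^{-m}E(\Omega).
$$
\end{prop}
\begin{proof}
1. Put $\gamma:=(q-2)/3$ and
$$
f(w,\xi):=\frac{\gamma}{w^2}+\Big(1+\frac1\gamma\Big)\frac{|\xi|^2}{w}.
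$$
For any positive function $u=w^{-1/\gamma}$ we have
\begin{equation}\label{change}
-\Delta u-u^{q-1}=\gamma^{-1}w^{-1-1/\gamma}\big(\Delta w-f(w,Dw)\big).
\end{equation}
So our $w$ solves $\Delta w=f(w,Dw)$. Let $\mathcal L:=\Delta-f_\xi\cdot D-f_w$ be the linearized operator, and define
$$
S(x):=\max_{y\in\Omega}\{w(x)+Dw(x)\cdot(y-x)-w(y)\}.
$$
This function is nonnegative and locally semiconvex, and $\{S>0\}=\Omega\setminus\Con(w)\ne\emptyset$.

2. We show that $\mathcal LS\ge0$. Fix $x$ and a maximizer $y$, so that $Dw(y)=Dw(x)=:\xi$. Set $\theta:=w(y)/w(x)$ and $y':=y+\theta(x'-x)$. The smooth function
$$
S_0(x'):=w(x')+Dw(x')\cdot(y'-x')-w(y')
$$
touches $S$ from below at $x$. There $DS_0=D^2w(x)(y-x)$ and
$$
\Delta S_0=D\Delta w(x)\cdot(y-x)+(2\theta-1)\Delta w(x)-\theta^2\Delta w(y).
$$
We have $D\Delta w=f_w\xi+D^2w\,f_\xi$ and $\xi\cdot(y-x)-S(x)=(\theta-1)w(x)$. Writing $w=w(x)$, we obtain
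$$
\mathcal LS_0(x)=(\theta-1)wf_w(w,\xi)+(2\theta-1)f(w,\xi)-\theta^2f(\theta w,\xi).
$$
This expression vanishes when $f$ is replaced by $w^{-1}$ or by $w^{-2}$, so it is zero. Thus $\mathcal LS\ge0$ almost everywhere, and by semiconvexity also in the sense of distributions. Linearizing \eqref{change}, we conclude that $\varphi:=uS/w$ satisfies
\begin{equation}\label{subsol}
-\Delta\varphi\le(q-1)u^{q-2}\varphi .
\end{equation}

3. Observe that $0\le\varphi\le u+\gamma\Upsilon$, where
$$
\Upsilon(x):=\sup_{y\in\Omega}Du(x)\cdot(x-y).
$$
Since $Du\in H^1(\Omega)$, we have $\Upsilon\in H^1(\Omega)$. The trace of $Du$ is a nonpositive multiple of the outer normal, so the convexity of $\Omega$ shows that $\Upsilon$ has zero trace. Hence $\varphi\in L^q(\Omega)$, and Hardy's inequality gives $\varphi/d\in L^2(\Omega)$, where $d$ is the distance to $\partial\Omega$.

Take compactly supported cutoffs $0\le\chi_j\le1$ that equal $1$ on $\{d\ge1/j\}$ and satisfy $|D\chi_j|\le C/d$. Testing \eqref{subsol} with $\chi_j^2\varphi$ gives
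$$
\lambda_q(\Omega)\|\chi_j\varphi\|_q^2\le\int_\Omega|D(\chi_j\varphi)|^2dx\le(q-1)\int_\Omega u^{q-2}\varphi^2dx+\int_\Omega\varphi^2|D\chi_j|^2dx .
$$
The last term tends to zero. By H\"older's inequality,
$$
\lambda_q(\Omega)\|\varphi\|_q^2\le(q-1)\Big(\int_{\{S>0\}}u^qdx\Big)^{1/m}\|\varphi\|_q^2 ,
$$
and $\varphi\not\equiv0$.
\end{proof}

From now on we associate with a solution $u$ of \eqref{LE} the function $v:=\sqrt{m\beta}\,u^{-1/\beta}$. It tends to $+\infty$ at $\partial\Omega$ and satisfies
\begin{equation}\label{veq}
v\Delta v=m(1+|Dv|^2),\qquad u^q=(m\beta)^mv^{-2m}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{ConcThm}]
Normalize $u$ so that it solves \eqref{LE}, and let $w=u^{-(q-2)/3}$. Our assumption reads $\beta\ge5n/2$, so $m\ge6$. As $w$ is a convex increasing function of $-\log u$, we have $\Con(-\log u)\subset\Con(w)$. Suppose $w$ is not convex. Since $(q-1)^{-m}=\big(\frac{m-1}{m+1}\big)^m$ increases with $m$, Propositions \ref{ABPProp} and \ref{GapProp} give
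\begin{equation}\label{numbers}
\int_\Omega u^qdx\ge\Big(e^{-2/15}+(5/7)^6\Big)E(\Omega).
\end{equation}
But $e^{-2/15}>7/8$ and $(5/7)^6>1/8$, while $\int u^qdx=E(\Omega)$. So $w$ is convex.

Since $w$ is a multiple of $v^{2/3}$, this means
\begin{equation}\label{third}
vD^2v\ge\tfrac13\,Dv\otimes Dv .
\end{equation}
By the theorem of Korevaar and Lewis \cite{KL}, a convex solution of $\Delta v=f(v,Dv)>0$ has a Hessian of constant rank if $1/f$ is convex in $v$. This applies to \eqref{veq}. The rank is $n$ at some point, so $D^2v>0$ in $\Omega$.
\end{proof}

\section{A lower bound for the Hessian}\label{HessSec}
Equation \eqref{veq} and the matrix $vD^2v$ are invariant under the dilations $v\mapsto\tau v(\cdot/\tau)$. We now bound this matrix from below by a universal constant.

A direct application of the maximum principle fails at points where $|Dv|$ is small, or where $Dv$ points along a direction of small curvature. Such points occur on the axis of a thin domain. We compensate with a corrector built from a tilted infimal convolution of $v$, which detects the thin directions.

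\begin{prop}\label{HessProp}
There is an absolute constant $C_0$ with the following property. Suppose $m\ge C_0n$ and $v$ is a positive solution of the equation in \eqref{veq} that tends to $+\infty$ at $\partial\Omega$. If $D^2v>0$ and \eqref{third} holds, then
\begin{equation}\label{twothirds}
vD^2v\ge\tfrac23I\quad\text{in }\Omega .
\end{equation}
\end{prop}
\begin{proof}
1. Let $\delta:=(n/m)^{1/2}$ and $b:=19/10$. We assume $\delta\le1/24$, and the constants in $O(\cdot)$ will be absolute. For $x\in\Omega$, $p\in\R^n$ and $|e|=1$, define
$$
\Psi(x,p):=\max_{z\in\Omega}\left\{1-\frac{v(z)}{v(x)}-\frac{p\cdot(x-z)}{v(x)}-\frac{|x-z|^2}{2\delta v(x)^2}\right\}
$$
and
$$
\Gamma(x,e):=1+b\,\Psi\big(x,2v_e(x)e\big).
$$
Then $0\le\Psi\le1+\delta|p|^2/2$, so $1\le\Gamma\le3+v_e^2/6$. For $\eta>0$ set
$$
a=a_\eta:=\inf_{x,e}\frac{vv_{ee}+\eta v^3}{\Gamma}.
$$
If $a_\eta\ge2/3$ along a sequence $\eta\to0$, then \eqref{twothirds} follows. So assume $a_\eta<2/3$ for all small $\eta$.

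Where the quotient is less than $1$, \eqref{third} gives $v_e^2\le18$ and $\eta v^3\le3$, and hence $\Gamma\le6$. Thus the infimum is attained at some $(x_0,e)$, and $a>0$. We will prove that
\begin{equation}\label{goal}
|Dv(x_0)|^2\le6\qquad\text{and}\qquad a\le30\,\eta\, v(x_0)^3
\end{equation}
if $\delta$ is small enough. This is impossible for small $\eta$. Indeed, the first inequality confines $x_0$ to a compact set independent of $\eta$. On that set $v$ is bounded, and $vv_{ee}$ has a positive lower bound.

2. After a translation and a dilation, we may suppose $x_0=0$ and $v(0)=1$. This replaces $\eta$ by $\eta v(x_0)^3$, which we again call $\eta$. At the origin, write
$$
\xi:=Dv,\qquad X:=|\xi|^2,\qquad t:=\xi\cdot e,\qquad M:=D^2v,\qquad \mu:=Me\cdot e .
$$
Then $\mu+\eta=a\Gamma$, and $t$, $\mu$, $\Psi$ and $\Gamma$ are all $O(1)$.

Let $z$ be the maximizer in $\Psi(0,2te)$, and put $y:=-z$ and $\zeta:=Dv(z)$. Optimality gives $\zeta=2te+y/\delta$. The convexity of $v$ has three consequences. First, $(\xi-\zeta)\cdot y\ge0$, so
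\begin{equation}\label{c1}
\xi\cdot\zeta=2t^2+\xi\cdot y/\delta\ge t^2+|te+y/\delta|^2\ge t^2 .
\end{equation}
Second, $h:=v(z)+\zeta\cdot y\le1$. Since $h=1-\Psi+|y|^2/(2\delta)$, we get
\begin{equation}\label{c2}
1-\Psi\le h\le1,\qquad |y|=O(\sqrt\delta),\qquad|\zeta|=O(1/\sqrt\delta).
\end{equation}
Third, $v(z)\ge1-\xi\cdot y$. Since $|\xi-2te|=|\xi|$, we get
\begin{equation}\label{c3}
\Psi\le\delta X/2,\qquad \mu\le a(1+\delta X),\qquad t^2\le3\mu\le2+2\delta X .
\end{equation}

Keeping $z$ fixed, we also see that $e$ minimizes $Me'\cdot e'+2ab(\xi\cdot e')(y\cdot e')$ among unit vectors $e'$. So $Me+ab((y\cdot e)\xi+ty)$ is parallel to $e$, and
\begin{equation}\label{Me}
|Me|^2\le\mu^2+16a^2|y|^2X\le a^2+O(a\delta X).
\end{equation}

3. Let $L:=\Delta-2m\,\xi\cdot D$. All derivatives below are evaluated at the origin. From \eqref{veq} and its first two derivatives,
\begin{gather*}
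Lv=m(1-X),\qquad L(v^{-1})=-m(1-X)+2X,\qquad L(Dv)=-m(1+X)\xi,\\
\Delta v_e=2m\,\xi\cdot Me-m(1+X)t,\qquad Lv_{ee}=2m|Me|^2-m(1+X)\mu-2t\Delta v_e .
\end{gather*}
We vary the direction along $\ell(x):=e+tx$, and set $f:=D^2v\,\ell\cdot\ell$ and $k:=|\ell|^2/v$. Then
$$
Lf=Lv_{ee}+4t\Delta v_e+2t^2\Delta v-4mt\,\xi\cdot Me,
$$
which simplifies to
\begin{equation}\label{Lf}
Lf=2m|Me|^2-m(1+X)\mu .
\end{equation}
Also $Dk=2te-\xi$, so $|Dk|^2=X$, and
\begin{equation}\label{Lk}
Lk=-m(1-X+4t^2)+2X+(2n-4)t^2\ge-m(1-X+4t^2).
\end{equation}

4. With $z$ still fixed, define
$$
y(x):=\frac{x-z}{v(x)},\qquad p(x):=\frac{2(Dv\cdot\ell)\,\ell}{|\ell|^2},\qquad
\psi(x):=1-\frac{v(z)}{v(x)}-p(x)\cdot y(x)-\frac{|y(x)|^2}{2\delta}.
$$
We claim that
\begin{equation}\label{Lpsi}
L\psi\ge m(1-X+2t^2)-O\big(m\sqrt\delta(1+X)\big),\qquad |D\psi||Dk|=O\big(m\sqrt\delta(1+X)\big).
\end{equation}
We have $Dy=I-y\otimes\xi$ and $Ly=-(2m+2)\xi+yL(v^{-1})$. Consequently,
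\begin{align*}
D\psi&=h\xi-\zeta-(Dp)^Ty,\\
L\psi&=h\big(m(1-X)-2X\big)+(2m+2)\,\xi\cdot\zeta-\delta^{-1}|I-y\otimes\xi|^2\\
&\qquad-y\cdot Lp-2\tr Dp+2y\cdot(Dp)\xi .
\end{align*}
To estimate $p$, write $p=2gR$ with $g:=Dv\cdot\ell$ and $R:=\ell/|\ell|^2$. Then
\begin{gather*}
Dg=Me+t\xi,\qquad Lg=mt(1-X),\\
DR=t(I-2e\otimes e),\qquad LR=(4-2n)t^2e-2mt(\xi-2te).
\end{gather*}
By \eqref{Me}, the operator norm of $Dp$ is $O(1+\sqrt X)$. Moreover,
$$
\tr Dp=2\mu+(2n-2)t^2=O(n),\qquad |Lp|=O(m(1+X)).
$$
By \eqref{c2} and \eqref{c3}, $h(1-X)\ge1-X-\delta X/2$ and $\delta^{-1}|I-y\otimes\xi|^2=O(n/\delta+X)$. Finally, $n/\delta=m\delta$ and $1/\sqrt\delta\le m\sqrt\delta$. These bounds, together with \eqref{c1} and \eqref{c2}, give \eqref{Lpsi}.

5. By the definition of $a$, we have $f\ge k\,\big(a(1+b\psi)-\eta v^3\big)$ near the origin, with equality at the origin. Hence
$$
Lf\ge\mu Lk+ab\,L\psi-\eta L(v^3)+2Dk\cdot(ab\,D\psi-3\eta\xi).
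$$
We insert \eqref{Lf}, \eqref{Lk}, \eqref{Lpsi} and $L(v^3)=3m(1-X)+6X$, and divide by $m$:
$$
0\le2|Me|^2-2X\mu+4t^2\mu-ab(1-X+2t^2)+\eta\Big(3-3X+\frac{12X}{m}\Big)+O\big(a\sqrt\delta(1+X)\big).
$$
Now use \eqref{c3}, \eqref{Me}, $\mu\ge a-\eta$ and $m\ge24$ to obtain
$$
0\le a\Big[2a-b-(2-b)X+(4-2b)t^2+O\big(\sqrt\delta(1+X)\big)\Big]+\eta\Big(3-\frac X2\Big).
$$
Since $a\le2/3$ and $t^2\le2+2\delta X$, the bracket is at most
$$
-\frac16-\frac X{10}+O\big(\sqrt\delta(1+X)\big).
$$
This is at most $-1/10$ once $\delta$ is below an absolute constant. Then $a/10\le\eta(3-X/2)$, which implies \eqref{goal}.
\end{proof}

\section{Comparison of extremals}\label{CompSec}
In this section we write $d:=2m-n$ and assume $d\ge5n$. We begin with a matrix inequality.

\begin{lem}\label{MatLem}
Suppose $P,Q\ge\frac23I$ are symmetric matrices with $\tr P=\tr Q$, and let $\theta>0$. Put $G:=P^{1/2}Q^{-1}P^{1/2}$ and $j:=\theta^{-d}\det G$. Then
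$$
\theta\tr\big((P-I)(G-I)\big)+d(\theta-1)\ge1-j+\mathcal R,
$$
where
$$
\mathcal R:=j-1-\log j+\frac\theta{15}|G-I|^2\ge0 .
$$
\end{lem}
\begin{proof}
Since $\tr(PG^{-1})=\tr Q=\tr P$, we have
$$
K:=\tr\big((P-I)(G-I)\big)=\tr\big(P(G+G^{-1}-2I)\big)-\tr(G-I).
$$
Choose an orthonormal basis in which $G$ is diagonal, with entries $g_i$. From $P\ge\frac23I$ and $G\le\frac32P$ we get $P_{ii}\ge\frac23\max\{1,g_i\}$. Thus
$$
K\ge\sum_i\Big(\tfrac23\,\omega(g_i)-(g_i-1)\Big),\qquad \omega(g):=\max\{1,g\}\frac{(g-1)^2}{g}\ge(g-1)^2 .
$$
Let $\nu:=n/d\le1/5$. For all $g>0$,
$$
g-1+\frac{g^{-\nu}-1}{\nu}=\int_1^g(1-\tau^{-1-\nu})\,d\tau\le\frac{1+\nu}2\,\omega(g)\le\frac35\,\omega(g).
$$
Here we used $1-\tau^{-1-\nu}\le(1+\nu)(\tau-1)$ for $\tau\ge1$, and $\tau^{-1-\nu}-1\le\frac{1+\nu}{2}(\tau^{-2}-1)$ for $\tau\le1$. By the arithmetic-geometric mean inequality,
$$
K-\frac1{15}|G-I|^2\ge\sum_i\frac{g_i^{-\nu}-1}\nu\ge d\big((\det G)^{-1/d}-1\big).
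$$
Therefore $\theta K+d(\theta-1)-\frac\theta{15}|G-I|^2\ge d(j^{-1/d}-1)\ge-\log j$.
\end{proof}

\begin{prop}\label{CompProp}
Let $\Omega=t_0\Omega_0+t_1\Omega_1$, where $\Omega_0,\Omega_1$ are bounded convex domains, $t_0,t_1>0$ and $t_0+t_1=1$. Let $v,v_0,v_1$ be associated with solutions of \eqref{LE} on $\Omega,\Omega_0,\Omega_1$, and suppose that each satisfies \eqref{twothirds}. Then
\begin{equation}\label{convexity}
\int_\Omega v^{-2m}dx\le t_0\int_{\Omega_0}v_0^{-2m}dx+t_1\int_{\Omega_1}v_1^{-2m}dx .
\end{equation}
If equality holds, then $v_0$ and $v_1$ are translates of $v$.
\end{prop}
\begin{proof}
1. Write $\xi:=Dv$ and $P:=vD^2v$. For $i=0,1$ set
$$
T_i:=(Dv_i)^{-1}\circ Dv,\qquad \theta_i:=v_i(T_i)/v,\qquad Q_i:=(v_iD^2v_i)(T_i).
$$
Then $T_i:\Omega\to\Omega_i$ is a diffeomorphism and $DT_i=\theta_iQ_i^{-1}P$. By \eqref{veq}, $\tr P=\tr Q_i=m(1+|\xi|^2)$. Let $G_i,j_i,\mathcal R_i$ be the quantities of Lemma \ref{MatLem} for the triple $(P,Q_i,\theta_i)$. Since $v^{-2m}j_i=v_i(T_i)^{-2m}\det DT_i$,
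\begin{equation}\label{mass}
\int_\Omega v^{-2m}j_i\,dx=\int_{\Omega_i}v_i^{-2m}dx .
\end{equation}

Differentiating \eqref{veq} gives $vD\Delta v=2mD^2v\,\xi-\Delta v\,\xi$. It follows that the matrix field $v^{-2m}(P-\xi\otimes\xi-I)$ is divergence free. We also have
$$
vD\theta_i=(DT_i^T-\theta_iI)\xi,\qquad \dv(v^{1-2m}\xi)=v^{-2m}\big(m-(m-1)|\xi|^2\big).
$$
Hence the vector field
$$
F_i:=v^{-2m}\big[(P-\xi\otimes\xi-I)(T_i-x)+(\theta_i-1)v\xi\big]
$$
satisfies
\begin{equation}\label{divF}
\dv F_i=v^{-2m}\big[\theta_i\tr\big((P-I)(G_i-I)\big)+d(\theta_i-1)\big]\ge v^{-2m}(1-j_i+\mathcal R_i).
\end{equation}

2. We may assume $0\in\Omega_0\cap\Omega_1$. For the moment, replace each $v_i$ by $\tau v_i(\cdot/\tau)$ with $\tau\in(0,1)$. This multiplies $T_i$ and $\theta_i$ by $\tau$ and leaves $G_i$ unchanged. Set
$$
T:=t_0T_0+t_1T_1,\qquad Y:=T-x,\qquad\sigma:=t_0\theta_0+t_1\theta_1-1,\qquad\phi:=v^{-\beta}.
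$$
The function $\phi$ is a multiple of the solution of \eqref{LE} on $\Omega$, and
$$
\beta(t_0F_0+t_1F_1)=(D\phi\otimes D\phi-\phi D^2\phi)Y-\sigma\phi D\phi-\beta\phi^2v^{-2}Y .
$$
The hypothesis $Y\cdot D\phi\ge\sigma\phi$ of Lemma \ref{BdryLem} amounts to
\begin{equation}\label{sign}
\beta\,\xi\cdot Y+t_0v_0(T_0)+t_1v_1(T_1)\le v\qquad\text{near }\partial\Omega .
\end{equation}

To verify it, note that $T$ takes values in $\tau\Omega$. So for some $\epsilon>0$, the points $T+\epsilon\xi/|\xi|$ stay in a compact subset of $\Omega$. By convexity,
$$
\xi\cdot Y+\epsilon|\xi|\le v(T+\epsilon\xi/|\xi|)-v(x)\le0\qquad\text{near }\partial\Omega .
$$
Also $v_i(T_i)\le v_i((1-s)T_i)+s\,\xi\cdot T_i$ for each $s\in(0,1)$. This shows that $v_i(T_i)=o(|\xi|)$ as $|\xi|\to\infty$. Since $|\xi|\to\infty$ at $\partial\Omega$, \eqref{sign} follows.

3. We apply Lemma \ref{BdryLem}, using \eqref{mass} and \eqref{divF}, and then send $\tau\to1$. By Fatou's lemma, the original functions satisfy
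$$
\int_\Omega v^{-2m}(1+t_0\mathcal R_0+t_1\mathcal R_1)\,dx\le t_0\int_{\Omega_0}v_0^{-2m}dx+t_1\int_{\Omega_1}v_1^{-2m}dx .
$$
This proves \eqref{convexity}. In the case of equality we have $\mathcal R_i\equiv0$, so $G_i=I$ and $\theta_i=1$. Then $DT_i=I$ and $v_i(T_i)=v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Choose $c\le\min\{2/3,2/C_0\}$. Then $m>2n/c$, so $d\ge5n$ and $m\ge C_0n$. By Theorem \ref{ConcThm} and Proposition \ref{HessProp}, the function $v$ associated with any extremal solution of \eqref{LE} satisfies \eqref{twothirds}. In view of \eqref{veq}, Proposition \ref{CompProp} gives
\begin{equation}\label{Econvex}
E(t_0\Omega_0+t_1\Omega_1)\le t_0E(\Omega_0)+t_1E(\Omega_1).
\end{equation}

$(i)$ Take $\Omega_0=\Omega_1=\Omega$, and let $v_0,v_1$ come from any two extremals. Equality holds in \eqref{Econvex}, so $v_1$ is a translate of $v_0$. The two functions have the same bounded domain, so they coincide.

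$(ii)$ Set $a_i:=E(\Omega_i)^{-1/d}=\lambda_q(\Omega_i)^{-1/\alpha}$, so that $E(\Omega_i/a_i)=1$. Applying \eqref{Econvex} to the sets $\Omega_i/a_i$ with $t_i=a_i/(a_0+a_1)$ gives
$$
E\left(\frac{\Omega_0+\Omega_1}{a_0+a_1}\right)\le1,
$$
which is the asserted inequality. Equality forces $\Omega_0/a_0$ and $\Omega_1/a_1$ to be translates of each other. Conversely, homothetic sets give equality by scaling.
\end{proof}

\begin{rem}
The factor in \eqref{numbers} exceeds $1.005$. So Theorem \ref{ConcThm} holds for every solution of \eqref{LE} with $\int u^qdx\le1.005\,E(\Omega)$. When $q\le2+c/n$, we may compare such a solution with the extremal by means of Proposition \ref{CompProp}, and the two must coincide. The extremal is thus separated from all other solutions of \eqref{LE} by a relative energy gap that is independent of the domain and the dimension.
\end{rem}

\begin{ex}
Let $2<q\le2+c/n$, and write $\lambda=\lambda_q(\Omega)$. In the framework of \cite{HL}, take the Banach space $L^q(\Omega)$ and the functional $\Phi(u)=\frac12\int_\Omega|Du|^2dx$ with domain $H^1_0(\Omega)$. The two schemes are the inverse iteration
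$$
-\Delta u_k=\|u_{k-1}\|_q^{2-q}|u_{k-1}|^{q-2}u_{k-1},\qquad u_k\in H^1_0(\Omega)\quad(k\in\N),
$$
and the doubly nonlinear flow
$$
\|\partial_tU\|_q^{2-q}|\partial_tU|^{q-2}\partial_tU=\Delta U,\qquad U(\cdot,t)\in H^1_0(\Omega)\quad(t\ge0).
$$
Theorem \ref{MainThm} supplies the simplicity hypothesis in the convergence theorems of \cite{HL}. Therefore, on every bounded convex domain, the limits
$$
\lim_{k\to\infty}\lambda^ku_k\qquad\text{and}\qquad\lim_{t\to\infty}e^{\lambda t}U(\cdot,t)
$$
exist in $H^1_0(\Omega)$ and are multiples of the positive extremal. When a limit is nonzero, the Rayleigh quotients along the corresponding scheme converge to $\lambda$.
\end{ex}

The restriction on $q$ enters the convexity argument only through Proposition \ref{ABPProp}, since Proposition \ref{GapProp} holds up to the critical exponent. We expect Theorems \ref{ConcThm} and \ref{MainThm} to hold throughout the subcritical range, but this remains open.

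\end{document}
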